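\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{Ancient Ricci flows emerging from flat Kummer orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brendle and Kapouleas constructed an ancient solution to the Ricci flow by gluing $16$ Eguchi-Hanson manifolds into the antipodal quotient of the cubic four-torus. Their construction uses a checkerboard pattern of orientations and a large group of symmetries.

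We remove the symmetry assumptions. For a generic flat torus, we show that an assignment of orientations to the $16$ orbifold points is realized by an ancient solution if and only if it is not constant. Each non-constant assignment is realized by a $14$-parameter family of solutions. For every flat torus, without exception, we realize a checkerboard pattern. In all cases the maximum of the Ricci curvature is bounded above and below by multiples of $(-t)^{-1}$.
\end{abstract}
\maketitle

\section{Introduction}

When a gluing construction for an elliptic equation is obstructed, the obstruction can often be read as the velocity of the gluing parameters under the associated heat flow. In this paper, we study this phenomenon for the Kummer construction and the Ricci flow.

Let $\Gamma\subset\R^4$ be a lattice, and let $X$ be the quotient of the flat torus $\T=\R^4/2\Gamma$ by $x\mapsto-x$. The set $S=\Gamma/2\Gamma$ of orbifold points has $16$ elements. A \emph{pattern} is a map $\sigma:S\to\{\pm1\}$, and we put $S_\pm=\sigma^{-1}(\pm1)$. Inserting an Eguchi-Hanson manifold with orientation $\sigma(p)$ at each point $p\in S$ gives a closed manifold $M_\sigma$ of signature $|S_-|-|S_+|$. If $\sigma$ is constant, this is the K3 surface, and the glued metrics can be perturbed to Ricci flat ones (see \cite{Donaldson}, \cite{LeBrun-Singer}, \cite{Topiwala}). Page \cite{Page} asked what happens for other patterns.

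Brendle and Kapouleas \cite{BK} considered the lattice $\Z^4$ and the checkerboard pattern $\sigma(a)=(-1)^{a_1+a_2+a_3+a_4}$. They imposed enough symmetry to leave one gluing parameter, and showed that the obstruction does not vanish. From this they obtained an ancient solution to the Ricci flow with
\[\sup|\Rm|=(c+o(1))\,(-t)^{\frac12},\qquad \sup|\Ric|=O((-t)^{-\frac12+\kappa})\quad\text{for each }\kappa>0.\]

We treat all patterns. We say that an ancient solution \emph{emerges from $(X,\sigma)$} if, as $t\to-\infty$, it is asymptotic to a gluing of $X$ with Eguchi-Hanson manifolds of orientations $\sigma(p)$ whose sizes $\varepsilon_p(t)$ tend to $0$ (see Definition \ref{chart}). Such a solution converges to $X$ in the Gromov-Hausdorff sense.

\begin{theorem}\label{main}
Let $\Gamma$ lie outside a certain proper real analytic subset of the space of lattices, and let $\sigma$ be any pattern. There is an ancient solution emerging from $(X,\sigma)$ if and only if $\sigma$ is not constant.

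More precisely, let $\sigma$ be non-constant, and let $m_p$ be positive numbers with $\sum_{S_+}m_p=\sum_{S_-}m_p=1$. Then there is such a solution on $M_\sigma\times(-\infty,0]$ with the following properties:
\begin{itemize}
\item[(i)] $\varepsilon_p(0)^4=m_p\sum_{\sigma(q)=\sigma(p)}\varepsilon_q(0)^4$ for each $p$. Up to translation in time, each solution in this $14$-parameter family is isometric to at most finitely many others.
\item[(ii)] As $t\to-\infty$, we have $\sum_p\varepsilon_p(t)^4=(c+o(1))\,(-t)^{-1}$ with $c>0$, and $C^{-1}(-t)^{\frac12}\le\sup|\Rm|\le(-t)^C$.
\item[(iii)] As $t\to-\infty$, we have $(\frac12-o(1))\,(-t)^{-1}\le\sup|\Ric|\le C\,(-t)^{-1}$.
\end{itemize}
\end{theorem}

If we are free to choose the pattern, then no lattice needs to be excluded. A non-trivial homomorphism $\sigma:S\to\{\pm1\}$ is a checkerboard pattern with respect to a suitable basis of $\Gamma$.

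\begin{theorem}\label{every}
For every lattice $\Gamma$, there are a non-trivial homomorphism $\sigma:S\to\{\pm1\}$ and an ancient solution emerging from $(X,\sigma)$ such that
\[\sup|\Rm|=(c+o(1))\,(-t)^{\frac12},\qquad\sup|\Ric|=\big(\tfrac12+o(1)\big)\,(-t)^{-1}\]
as $t\to-\infty$, where $c>0$. For $\Gamma=\Z^4$, one may take the pattern of \cite{BK}.
\end{theorem}

The lattices excluded in Theorem \ref{main} are those for which one of finitely many explicit determinants vanishes (see Definition \ref{regular}). We do not know whether Theorem \ref{main} remains true for them. We also do not prove any uniqueness statement.

Our work builds on several earlier results. Biquard \cite{Biquard} expressed the obstruction to gluing an Eguchi-Hanson manifold into an Einstein orbifold in terms of the self-dual curvature $\mathbf{R}^+$ at the orbifold point. Ozuch \cite{Ozuch} computed the interactions between Eguchi-Hanson manifolds on a general flat Kummer orbifold; the lattice sums below are his. Deruelle and Ozuch \cite{DO} found that the gluing parameter moves by $\dot\zeta=2\,\mathbf{R}^+\zeta$ under the normalized Ricci flow. They constructed ancient and immortal solutions from orbifolds for which $\mathbf{R}^+$ is definite. In our situation, $\mathbf{R}^+$ is created by the other bubbles and is trace-free to leading order, so it is never definite. For this reason, the symmetries of \cite{BK} are described in \cite{DO} as crucial for the existence of the flow. Theorem \ref{main} shows that they can be dispensed with.

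The proof has two parts. In Sections \ref{estimates}--\ref{evolution}, we show that the $48$ gluing parameters follow the gradient flow of a quartic polynomial $F$. We need estimates which are uniform in the ratios of the $16$ sizes. To obtain them, we work with the curvature rather than with a perturbation of the metric, and we define the parameters as periods of almost parallel two-forms. The blow-up argument in Proposition \ref{decay} follows \cite{BK}, and the use of the connection on $\Lambda^+$ goes back to \cite{Biquard}. In Sections \ref{sums}--\ref{existence}, we construct a $14$-dimensional relative cycle of parameters on which $F>0$. A degree argument then selects initial data whose flows have an ancient limit in which all $16$ bubbles survive.

\section{The Eguchi-Hanson metrics and their interaction}

Let $g_0$ denote the flat metric, and let $E_\pm=\Lambda^\pm\R^4$. We normalize the inner product on two-forms so that a K\"ahler form has length $1$. The curvature operator $\mathcal R$ is normalized to be the identity on the unit sphere. For $x\ne0$, the reflection in $x^\perp$ induces isometries $\rho_x:E_\pm\to E_\mp$. For $\zeta\in E_\pm$ and a trace-free symmetric endomorphism $Q\in S^2_0E_\pm$, we put
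\[Q(\zeta)=\zeta\otimes\zeta-\tfrac13|\zeta|^2\,\mathrm{id},\qquad K(x)\,Q=12\,|x|^{-6}\,\rho_x\,Q\,\rho_x\in S^2_0E_\mp.\]
The tensors $Q(\zeta)$ span $S_0^2E_\pm$, and $Q(\zeta)$ determines $\zeta$ up to sign.

Given $\zeta\in E_\pm\setminus\{0\}$, let $\varepsilon=|\zeta|^{\frac12}$ and $r=(\varepsilon^4+|x|^4)^{\frac14}$. Let $\alpha_1,\alpha_2,\alpha_3$ be obtained by contracting $|x|^{-2}x$ with an orthonormal basis of $E_\pm$ whose first element is $\zeta/|\zeta|$. The Eguchi-Hanson metric
\[g_\zeta=(1-\varepsilon^4r^{-4})^{-1}\,dr^2+r^2\,(1-\varepsilon^4r^{-4})\,\alpha_1^2+r^2\,(\alpha_2^2+\alpha_3^2)\]
on $(\R^4\setminus\{0\})/\{\pm1\}$ is completed by a two-sphere $\Sigma$ with $\Sigma\cdot\Sigma=\mp2$. We recall the following facts (see \cite{Biquard}, \cite{BK}, \cite{Ozuch}).
\begin{itemize}
\item[(a)] Each orthonormal basis $e_i$ of $E_\pm$ is the limit at infinity of a parallel frame $\omega_i$ of $\Lambda^\pm$. For a suitable orientation of $\Sigma$, we have $\int_\Sigma\omega_i=\pi\,\langle\zeta,e_i\rangle$.
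\item[(b)] We have $g_\zeta=g_0+h_\zeta+O(\varepsilon^8|x|^{-8})$, where $h_\zeta$ is quadratic in $\zeta$ and homogeneous of degree $-4$ in $x$. The linearized curvature of $h_\zeta$ is the Weyl tensor $K(x)\,Q(\zeta)$. Moreover, $|\Rm|=c_0\,\varepsilon^4r^{-6}$ for a constant $c_0$.
\item[(c)] We have $|\nabla r|\le1$, $|\nabla^2r^2|\le C$, and $\Delta r^2=8$.
\item[(d)] Every closed section of $\Lambda^\mp$ which is $O(r^{-1})$ is a multiple of a form $\psi$ with $|\psi|=\varepsilon^4r^{-4}$ and $\int_\Sigma\psi=\pi\varepsilon^2$. This follows from Biquard's description of the decaying kernel of the Lichnerowicz Laplacian; see \cite[Proposition 5.1]{BK}.
\end{itemize}

We call a function $W$ with values in $S^2_0E_\pm$ a \emph{Weyl field} if the two-form $We$ is closed for each $e\in E_\pm$. This is the second Bianchi identity for a linearized curvature tensor with zero Ricci contraction. We include a proof of the following classical fact.

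\begin{lemma}\label{weyl}
A Weyl field on a punctured ball or on $\R^4\setminus\{0\}$ has harmonic components and is a sum of homogeneous Weyl fields. The degrees are integers which are either $\ge0$ or $\le-6$. The Weyl fields of degree $-6$ are the fields $K(x)\,Q$.
\end{lemma}

\begin{proof}
We consider $E_+$. Closed self-dual forms have harmonic components, so we may expand $W$ in spherical harmonics. Each homogeneous term is again a Weyl field. A term of negative degree has the form $P(\partial)|x|^{-2}$, where $P$ is a harmonic polynomial of some degree $k$ with values in $S^2_0E_+$. The equation says that $\xi\wedge P(\xi)e=0$ for every complex null vector $\xi$. In spinor notation, $\xi=\lambda\otimes\mu$, and the self-dual forms annihilated by $\xi\wedge$ are the multiples of $\lambda^2$. Since $P(\xi)$ is symmetric, $P(\lambda\otimes\mu)=f(\lambda,\mu)\,\lambda^2\otimes\lambda^2$ for a polynomial $f$ of bidegree $(k-4,k)$. A harmonic polynomial is determined by its restriction to the null cone. Hence $P=0$ if $k<4$, and for $k=4$ the solutions form a space of dimension at most $5$. By (b), this space contains the fields $K(x)\,Q$.
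\end{proof}

For $s\in S\setminus\{0\}$, let $K_s=\sum_{a\in s}K(a)$, where the sum is over the coset $s\subset\Gamma$ and converges absolutely. A \emph{configuration} is a vector $\zeta=(\zeta_p)\in\bigoplus_{p\in S}E_{\sigma(p)}$. We define
\begin{gather*}
W_p(\zeta)=\sum_{\sigma(q)\ne\sigma(p)}K_{p-q}\,Q(\zeta_q),\\
F(\zeta)=\sum_{p\in S_+}\langle W_p(\zeta)\,\zeta_p,\zeta_p\rangle=\sum_{q\in S_-}\langle W_q(\zeta)\,\zeta_q,\zeta_q\rangle.
\end{gather*}
The polynomial $F$ is quadratic in $\zeta_+=(\zeta_p)_{p\in S_+}$ and in $\zeta_-=(\zeta_q)_{q\in S_-}$. Its gradient is given by $\nabla_pF=2\,W_p(\zeta)\,\zeta_p$. For the configuration of \cite{BK}, we have $W_p\zeta_p=8\omega\,\varepsilon^4\zeta_p$, where $\omega>0$ is the constant in \cite[Proposition 4.2]{BK}. In that case, $\dot\zeta=\nabla F$ reduces to their equation $\dot\varepsilon=8\omega\,\varepsilon^5$.

\section{Uniform estimates for flows close to the glued metrics}\label{estimates}

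After scaling, we may assume that non-zero vectors in $\Gamma$ have length at least $10$. Let $\zeta$ be a small configuration with non-zero entries. We obtain a manifold $M_\zeta\cong M_\sigma$ by replacing each $p\in S$ by the sphere $\Sigma_p$ of $g_{\zeta_p}$. Let $\bar g_\zeta$ be the metric which equals $g_{\zeta_p}$ for $|x-p|\le2$, equals $g_0$ at distance at least $3$ from $S$, and interpolates by a fixed radial cutoff function in between. Let $U_p\subset M_\zeta$ be the region $\{|x-p|\le1\}$, including $\Sigma_p$, and let $\Omega$ be the closure of the complement of these regions. We put $r=(|\zeta_p|^2+|x-p|^4)^{\frac14}$ on $U_p$ and $r=1$ elsewhere.

\begin{definition}\label{chart}
Let $g$ be a metric on $M=M_{\zeta^0}$. An \emph{$\eta$-chart} for $g$ is a diffeomorphism $\Phi:M_\zeta\to M$, with $|\zeta|\le\eta$, which is the identity on $\Omega$ and satisfies $r^k\,|\nabla^k(\Phi^*g-\bar g_\zeta)|\le\eta$ for $k\le10$. An ancient solution \emph{emerges from $(X,\sigma)$} if, for each $\eta>0$ and all sufficiently large $-t$, the metric $g(t)$ is isometric to a metric with an $\eta$-chart.
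\end{definition}

On $U_p$, let $A$ denote the diagonal block of $\mathcal R$ on $\Lambda^{\sigma(p)}$. The curvature of the bundle $\Lambda^{\sigma(p)}$ consists of $A$ and the trace-free Ricci tensor. We define $\varepsilon_p$ by $\max_{U_p}|\Rm|=c_0\,\varepsilon_p^{-2}$, and we put
\[\delta=\sum_p\varepsilon_p^4,\qquad N=\max\Big\{\sup_\Omega|\Rm|,\ \max_p\,\sup_{U_p}\,(|A|+|\Ric|)\Big\}.\]
In an $\eta$-chart, we have $\varepsilon_p^2=(1+O(\eta))\,|\zeta_p|$.

\begin{definition}
A Ricci flow $g(t)$, $t\in[0,T]$, with $g(0)=\bar g_{\zeta^0}$ is \emph{$\eta$-admissible} if, for each $t$, the metric $g(t)$ has an $\eta$-chart and $N(t)\le\eta$.
\end{definition}

We choose a chart at each time, and write $r_t$ for the resulting weight function when the time matters. Let $4\kappa$ be the first non-zero eigenvalue of the Laplacian on $\T$, and put
\[\bar N(t)=\max_{0\le s\le t}e^{-\kappa(t-s)}\,(N(s)+\delta(s)),\qquad w(t)=\bar N(t)^{\frac54}+e^{-\kappa t}\,\delta(t).\]

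In this section and the next two, all flows are $\eta$-admissible with $\eta\le\eta_0$. The small number $\eta_0$ and all constants depend only on $\Gamma$, unless stated otherwise. In particular, they do not depend on $T$ or on the ratios $\varepsilon_p/\varepsilon_q$. When arguing by contradiction, we may therefore consider a sequence of flows with $\eta\to0$. We usually suppress the index of the sequence and pass to subsequences freely.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] For $s\le t$, the ratios $r_s/r_t$ and $\varepsilon_p(s)/\varepsilon_p(t)$ and their reciprocals are at most $C\exp(C\int_s^tN)$.
\item[(ii)] We have $|\nabla^k\Rm|\le C_k\,r^{-2-k}$ and $|\nabla^k\Ric|\le C_k\,\bar N\,r^{-k}$.
\item[(iii)] If $L\ge1$ and $L\eta$ is small, then an $\eta$-chart at time $t$ is a $CL\eta$-chart at all times $s$ with $|s-t|\le L$.
\end{itemize}
\end{lemma}

\begin{proof}
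The ball of radius $Cr(x)$ about a point $x$ contains a homologically non-trivial two-sphere, whereas the ball of radius $C^{-1}r(x)$ lies in a contractible set. Since $|\Ric|\le CN$, this gives (i) for $r$. Moreover, $\varepsilon_p$ is comparable to $\min_{U_p}r$.

By (i), the curvature is at most $Cr^{-2}$ on a parabolic neighborhood of size $C^{-1}r$ of each point. Shi's local estimates, in the version with bounds on the initial metric (see \cite[Chapter 3]{MT}), give the first part of (ii). The equation $\partial_t\Ric=\Delta_L\Ric$ then bounds $r^k|\nabla^k\Ric|$ by a constant times the supremum of $|\Ric|$ over such a neighborhood, plus $C_k\,\delta(0)$ if $t\le1$. This proves (ii), and (iii) follows by integrating in time.
\end{proof}

In particular, if $\eta_0$ is small, then
\begin{equation}\label{slow}
\delta(s)\le Ce^{\kappa(t-s)}\,\delta(t),\qquad\frac{w(s)}{r_s}\le Ce^{2\kappa(t-s)}\,\frac{w(t)}{r_t}\qquad\text{for }s\le t.
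\end{equation}

\begin{lemma}\label{neck}
On $U_p$, we have
\[|\Rm|\le C\,(\varepsilon_p\,r^{-3}+\bar N\,r^{-1})\qquad\text{and}\qquad|\Rm|\le C\,\bar N\,r^{-\frac{13}2}.\]
On each fixed compact subset of $X\setminus S$, we have $|\nabla^k\Rm|\le C_k\,\bar N$.
\end{lemma}

\begin{proof}
Let $\varpi$ be either of the two weights. Suppose that $\max_{U_p}|\Rm|/\varpi\to\infty$ along a sequence, the maximum being attained at $x_j$. Since $|\Rm|\le Cr^{-2}$ and $\varepsilon_p^4\le\bar N$, we must have $r(x_j)/\varepsilon_p\to\infty$. We rescale distances by $r(x_j)$ and divide the curvature by $|\Rm|(x_j)$. We use the identity $\Delta\Rm=\nabla^2\Ric+\Rm*\Rm$, written schematically. By Lemma \ref{basic} and elliptic estimates, the normalized curvature converges in $C^1_{loc}$ to a non-zero limit on flat space. Since $|\Ric|\le C\bar N\le C\varpi$, this limit is a pair of Weyl fields.

If $r(x_j)\to0$, the limit is defined on $\R^4\setminus\{0\}$ and is bounded by $C(|x|^{-3}+|x|^{-1})$ or by $C|x|^{-\frac{13}2}$. This contradicts Lemma \ref{weyl}. Otherwise, the limit is defined on a punctured ball which overlaps the interior of $\Omega$. It vanishes on the overlap, which contradicts analyticity. The last assertion follows from the same elliptic estimates.
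\end{proof}

\begin{lemma}\label{coframe}
Consider a sequence with $\eta\to0$. Let $D$ be either $\Omega$ or a fixed annulus about a point of $S$, and let $\tilde D\subset\T$ be its double cover. There are odd orthonormal coframes $\vartheta^k$ on $\tilde D$ which converge to $dx^k$, and whose connection forms $b^{kl}$ are $O(\bar N)$ in $C^3$. If $D$ is an annulus, there are odd coordinates $y$ which converge to $x$ and satisfy $dy^k=\vartheta^k+O(\bar N)$ in $C^3$.
\end{lemma}

\begin{proof}
We orthonormalize the forms $dx^k$. The connection forms are even, so they descend to $D$, and they tend to $0$. By the implicit function theorem, a gauge transformation close to the identity makes them coclosed with zero normal component on $\partial D$. Since $H^1(D;\R)=0$, the elliptic estimate gives $\|b\|\le C\,\|db\|\le C\,(\bar N+\|b\|^2)$ in H\"older norms. Hence $b=O(\bar N)$. It follows that $d\vartheta^k=O(\bar N)$, so $\vartheta^k$ differs from an odd closed form by $O(\bar N)$. The double cover of an annulus is simply connected, so this form is exact.
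\end{proof}

Away from the bubbles, the Ricci tensor is smaller than the full curvature by a power of $\bar N$, once an initial transient has decayed.

\begin{proposition}\label{decay}
We have $|\nabla^k\Ric|\le C_k\,w\,r^{-1-k}$.
\end{proposition}

\begin{proof}
By the proof of Lemma \ref{basic}, it suffices to consider $k=0$. Suppose that $P=\sup r\,|\Ric|/w\to\infty$ along a sequence, and that $r\,|\Ric|/w\ge P/2$ at $(x_j,t_j)$. Since $|\Ric|\le C\bar N$ and $w\ge\bar N^{\frac54}$, we have $r(x_j)\ge C^{-1}P\,\bar N^{\frac14}$. Thus $r(x_j)/\varepsilon_p\to\infty$ for every $p$.

We rescale parabolically by $r(x_j)$, and divide the Ricci tensor by $|\Ric|(x_j,t_j)$. In the limit, we obtain a non-zero solution $u$ of the heat equation on a flat background. If the rescaled initial time stays bounded, then $u$ has zero initial data, and we extend it by zero to earlier times.

If $r(x_j)\to0$, then $u$ is defined on $(\R^4\setminus\{0\})\times(-\infty,0]$ and satisfies $|u|\le C|x|^{-1}$. Such a solution vanishes by \cite[Proposition 5.3]{BK}.

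Otherwise, we may omit the rescaling. Then $u$ is defined on $(\T\setminus S)\times(-\infty,0]$, and \eqref{slow} gives $|u|\le Ce^{-2\kappa s}\,d(x,S)^{-1}$. The equation therefore holds on $\T$ in the sense of distributions. By Fourier expansion and the choice of $\kappa$, the tensor $u$ is constant.

To show that this constant is zero, we use the coframe of Lemma \ref{coframe} on $\Omega$ at time $t_j$. Let $\mathcal R^{mn}$ be the curvature forms. Up to a fixed factor, the three-forms $\mathcal E_k=\epsilon_{klmn}\,\vartheta^l\wedge\mathcal R^{mn}$ are the Hodge duals of the rows of the Einstein tensor. The structure equations give Sparling's identity
\[\mathcal E_k=-d(\epsilon_{klmn}\,\vartheta^l\wedge b^{mn})+O(\bar N^2).\]
Every class in $H^1(\T;\R)$ has a representative $\beta$ supported in the interior of $\tilde\Omega$, and then $\int\beta\wedge\mathcal E_k=O(\bar N^2)=o(Pw)$. In the limit, we obtain constant three-forms which pair to zero with $H^1(\T;\R)$. Hence $u=0$, a contradiction.
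\end{proof}

\begin{proposition}\label{inner}
On $U_p$, we have $|\nabla A|\le C\bar N$ and $|\Ric|\le C\,(\bar N\,\varepsilon_p\,r^{-1}+w)$.
\end{proposition}

\begin{proof}
Fix $t$, and use the chart at time $t$ for all $s\in[\max\{t-1,0\},t]$. Put $\tau=s-t+1$ and $\Box=\partial_s-\Delta$. By (c) and Lemma \ref{basic}, we have $\Delta r^2=8+O(\eta)$ and $|\nabla r|\le1+O(\eta)$. Consequently,
\[\Box r\le-2r^{-1},\qquad\Box r^{-1}\ge\tfrac12r^{-3},\qquad\Box(r^2+\tau)^{-\frac12}\ge0.\]
Note that $A$ and $\Ric$ vanish on $U_p$ at time $0$.

In Uhlenbeck's gauge, $\Box A$ is a quadratic expression in $A$ and $\Ric$ (see \cite{Hamilton}). Commuting $\nabla$ with $\Box$ on $A$ involves only $\Ric$, the curvature of $\Lambda^{\sigma(p)}$, and their first derivatives. Hence
\begin{align*}
\Box|A|^2&\le-2\,|\nabla A|^2+C\bar N^3,\\
\Box|\nabla A|^2&\le C\bar N\,|\nabla A|^2+C\bar N^2\,r^{-1}\,|\nabla A|.
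\end{align*}
Let $P=\sup\tau^{\frac12}|\nabla A|$. For a suitable constant $C$, the function
\[\tau\,|\nabla A|^2+|A|^2+C\bar N^2\,(\bar N+P)\,r\]
is a subsolution. On $\partial U_p$, we have $|\nabla A|\le C\bar N$ by Lemma \ref{neck}. The maximum principle gives $P^2\le C\bar N^2\,(1+P)$, and so $P\le C\bar N$.

Next, Lemma \ref{neck} implies $\Box|\Ric|\le C\bar N\,(\varepsilon_p\,r^{-3}+\bar N\,r^{-1})$ in the barrier sense. By Proposition \ref{decay}, a fixed multiple of
\[w\,(r^2+\tau)^{-\frac12}+\bar N\,\varepsilon_p\,r^{-1}+\bar N^2\,(2-r)\]
is an upper barrier for $|\Ric|$. Setting $\tau=1$ gives the second estimate.
\end{proof}

\section{The leading term in the curvature}

We now define the gluing parameters of $g(t)$. We describe the case $\sigma(p)=+1$; the other case is obtained by reversing the orientation.

In a chart, the normal exponential map of the model metric makes $U_p$ a disc bundle over $\Sigma_p$. Contracting the fibers does not increase $r$ or lengths in the model metric. Hence the associated homotopy operator $\mathcal H$ has the following property: if $|\phi|\le r^k$ with $k\ge0$, then $|\mathcal H\phi|\le Cr^{k+1}$.

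The curvature of $\Lambda^+$ is $O(\bar N)$, and $\Sigma_p$ has size comparable to $\varepsilon_p$. Radial frames over two hemispheres of $\Sigma_p$ therefore have a nearly constant transition function. Interpolating between them gives an orthonormal frame over $\Sigma_p$ with connection form $O(\bar N\varepsilon_p)$. We extend it by parallel transport along the radial lines of the fibers. This adds $\mathcal H$ of the curvature to the connection form. We obtain an orthonormal frame $\omega_i$ of $\Lambda^+$ over $U_p$, and forms $\omega_i'=\omega_i-\mathcal H\,d\omega_i$, such that
\begin{equation}\label{frame}
|\nabla\omega_i|\le C\bar N\,r,\qquad d\omega_i'=0,\qquad|\omega_i'-\omega_i|\le C\bar N\,r^2.
\end{equation}
Moreover, $\omega_i'$ and $\omega_i$ have the same restriction to $\Sigma_p$.

Fix an orthonormal basis $e_i$ of $E_+$ and a point $y_p\in\partial U_p$. After a constant rotation, $\omega_i(y_p)$ is the image of $e_i$ under the positive symmetric isometry between $g_0$ and $g(t)$ at $y_p$. We define
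\[z_p(t)=\frac1\pi\sum_i\Big(\int_{\Sigma_p}\omega_i\Big)\,e_i\in E_+,\]
where $\Sigma_p$ is oriented so as to be homologous to the initial sphere. By (a), we have $|z_p|=(1+O(\eta))\,\varepsilon_p^2$ and $z_p(0)=\zeta^0_p+O(\delta\,\varepsilon_p^2)$.

By \eqref{frame}, another choice of frame changes $z_p$ by $O(\bar N\varepsilon_p^2)$. The same is true if $\Sigma_p$ is replaced by a homologous sphere of area $O(\varepsilon_p^2)$ in $\{r\le C\varepsilon_p\}$, since $\omega_i'$ is closed. This applies to the sphere of any other chart.

\begin{proposition}\label{leading}
Consider a sequence of flows with $\eta\to0$, and times $t$ such that $t\to\infty$ or $\delta(t)/\bar N(t)\to0$. At these times, the following holds:
\begin{itemize}
\item[(i)] $\Rm=\sum_{a\in\Gamma}K(x-a)\,Q(z_a)+o(\bar N)$ on compact subsets of $X\setminus S$.
\item[(ii)] On $\Sigma_p$, the matrix of $A$ in the frame $\omega_i$ is $W_p(z)+o(\bar N)$.
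\item[(iii)] $\sup_{U_p}|\Ric|=|\nabla_pF(z)|/|z_p|+o(\bar N)$.
\end{itemize}
\end{proposition}

\begin{proof}
Our assumptions imply $w=o(\bar N)$. We may assume that $z/\bar N^{\frac12}\to\hat z$. By Lemma \ref{neck} and Proposition \ref{decay}, $\Rm/\bar N$ converges on $\T\setminus S$ to a pair of Weyl fields $\hat W=(\hat W^+,\hat W^-)$. Near $p$, the field $\hat W^{\sigma(p)}$ is bounded, and the other one is $O(|x-p|^{-\frac{13}2})$. By Lemma \ref{weyl}, there is a tensor $Q_p\in S_0^2E_{\sigma(p)}$ such that $\hat W-K(x-p)\,Q_p$ extends smoothly across $p$.

\textit{Step 1:} We claim that $\hat W=\sum_aK(x-a)\,Q_a$. The difference is harmonic on $\T$, hence constant. For each $e\in E_\pm$, the two-form $\hat We$ is exact on $\tilde\Omega$ by Lemma \ref{coframe}. Each two-form $(K(x)Q)e$ is closed and homogeneous, so it has a primitive which is $O(|x|^{-5})$. These primitives can be summed over the lattice. Thus the constant difference takes values in exact two-forms on $\tilde\Omega$, and therefore vanishes.

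\textit{Step 2:} We claim that $Q_p=Q(\hat z_p)$. For exactly hyperk\"ahler ALE metrics, the corresponding relation is due to Kronheimer (see \cite{BH}). We may assume that $p=0$ and $\sigma(p)=+1$. Fix a small $\varrho>0$, and take the coordinates $y$ of Lemma \ref{coframe} on the annulus $\{\frac\varrho2\le|x|\le2\varrho\}$. In these coordinates, $(g-g_0)/\bar N$ converges in $C^2$ to a tensor $h$ with linearized curvature $\hat W$. After rotations of the coordinates which tend to the identity, $(\omega_i-e_i)/\bar N$ converges uniformly to a form $\phi_i$.

Let $D\subset U_p$ be the region enclosed by $\{|y|=\varrho\}$. On $\partial D\cong\mathbb{RP}^3$, we may write $\omega_i'=d\beta_i$, where $\beta_i-\frac12\iota_ye_i=O(\bar N)$ in $L^2$. Since $\Sigma_p\cdot\Sigma_p=-2$, Stokes' theorem and \eqref{frame} give
\begin{equation}\label{cup}
\begin{split}
\int_{\partial D}\beta_i\wedge d\beta_k&=\int_D\omega_i'\wedge\omega_k'+\frac12\int_{\Sigma_p}\omega_i'\int_{\Sigma_p}\omega_k'\\
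&=2\operatorname{vol}(D)\,\delta_{ik}+\frac{\pi^2}2\,\langle z_p,e_i\rangle\,\langle z_p,e_k\rangle+O(\bar N\varrho^6).
\end{split}
\end{equation}
Let $\Theta$ denote the trace-free part of the matrix
\[\frac12\int_{\partial D}(\iota_ye_i\wedge\phi_k+\iota_ye_k\wedge\phi_i).\]
We take the trace-free part of \eqref{cup}, divide by $\bar N$, and pass to the limit. This gives $\Theta=\frac{\pi^2}2\,Q(\hat z_p)+O(\varrho^6)$, with a constant independent of $\varrho$.

On $\partial D$, the form $\iota_ye_i\wedge e_k$ is $\delta_{ik}$ times a fixed three-form. Hence $\Theta$ is unchanged by infinitesimal rotations of the frame. It is therefore a linear function $\Theta(h)$ of $h$ alone, and $|\Theta(h)|\le C\varrho^4\sup|h|$. If $h=\mathscr L_Vg_0$, we may take $\phi_i=d\iota_Ve_i$. The matrix above then equals $\int_{\partial D}\iota_V(e_i\wedge e_k)$, so $\Theta(h)=0$. Applying \eqref{cup}, with no error term, to Eguchi-Hanson metrics of size tending to $0$ shows that $\Theta(h_\zeta)=\frac{\pi^2}2\,Q(\zeta)$.

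Now write $Q_p=\sum_lc_l\,Q(\zeta^{(l)})$. The smooth field $\hat W-K(x)\,Q_p$ satisfies the Bianchi identities. It is therefore the linearized curvature of an even tensor $h'=O(|x|^2)$, which does not depend on $\varrho$. The tensor $h-h'-\sum_lc_l\,h_{\zeta^{(l)}}$ has zero linearized curvature on a simply connected annulus, so it is a Lie derivative of $g_0$. Thus $\Theta(h)=\frac{\pi^2}2\,Q_p+O(\varrho^6)$. Letting $\varrho\to0$ proves the claim, and with it (i).

\textit{Step 3:} By Proposition \ref{inner} and \eqref{frame}, the matrix of $A$ in the frame $\omega_i$ has oscillation at most $C\varrho\bar N$ on $\{r\le\varrho\}$. On compact subsets of the punctured ball, $\omega_i\to e_i$. Applying (i) at radius $\varrho$ and letting $\varrho\to0$ gives (ii).

\textit{Step 4:} We rescale by $\varepsilon_p$ to obtain an Eguchi-Hanson metric of size $1$ with a parallel frame $\omega_i$. Let $v=\lim z_p/|z_p|$. The forms $\mathcal R(\omega_i)$ are the curvature forms of $\Lambda^+$. With suitably normalized connection forms $b_i$, we therefore have
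\begin{equation}\label{structure}
\mathcal R(\omega_i)=db_i+O(|b|^2).
\end{equation}
Hence the limit of $\mathcal R(\omega_i)/\bar N$ is exact. Its self-dual part is the parallel form $W_p(\hat z)\,\omega_i$. Its anti-self-dual part is thus closed, and it is $O(r^{-1})$ by Proposition \ref{inner}. By (d), it equals $c_i\psi$ for a constant $c_i$. Integrating over $\Sigma$ gives $|c|=|W_p(\hat z)\,v|$. The corresponding Ricci tensor is trace-free and has norm $2\,|c|\,|\psi|$, whose maximum is $2\,|c|$. Finally, Proposition \ref{inner} gives $|\Ric|\le(C\lambda^{-1}+o(1))\,\bar N$ for $r\ge\lambda\varepsilon_p$. This proves (iii).
\end{proof}

\begin{corollary}\label{bound}
We have $\bar N(t)\le C\,\delta(t)$.
\end{corollary}

\begin{proof}
Suppose that $\delta(t)/\bar N(t)\to0$ along a sequence. Let $s\le t$ be a time at which the maximum defining $\bar N(t)$ is attained. Then $\bar N(s)=N(s)+\delta(s)=e^{\kappa(t-s)}\bar N(t)$, and \eqref{slow} gives $\delta(s)/\bar N(s)\to0$. By Proposition \ref{leading}, the quantities $\sup_\Omega|\Rm|$ and $\sup_{U_p}|\Ric|$ are $o(\bar N)$ at time $s$. The same holds for $\sup_{U_p}|A|$, by Proposition \ref{leading}(i) and the gradient estimate in Proposition \ref{inner}. Hence $N(s)=o(\bar N(s))$, a contradiction.
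\end{proof}

\section{The evolution of the gluing parameters}\label{evolution}

\begin{proposition}\label{ode}
If $L\ge1$ and $L\eta$ is small, then $|z_p(s)-z_p(t)|\le C_L\,\delta(t)\,|z_p(t)|$ for $t\le s\le t+L$. Moreover, given $\theta>0$, there are an integer $L\ge1$ and numbers $t_*,\eta>0$ such that every $\eta$-admissible flow on $[0,t+L]$ with $t\ge t_*$ satisfies
\begin{equation}\label{step}
|z(t+L)-z(t)-L\,\nabla F(z(t))|\le\theta L\,|z(t)|^3.
\end{equation}
\end{proposition}

\begin{proof}
Let $\sigma(p)=+1$. We fix the chart and the sphere $\Sigma_p$ at time $t$. We evolve the frame by Uhlenbeck's equation $\partial_s\omega_i=-\Ric\cdot\,\omega_i$, where $\Ric$ acts as a derivation. The frame remains an orthonormal frame of $\Lambda^+$.

Up to sign, the time derivative of its connection form $b$ is the divergence of the curvature of $\Lambda^+$. By the Bianchi identity, this divergence can be expressed either through $\nabla\Ric$ or through $\nabla A$. Propositions \ref{decay} and \ref{inner} and Corollary \ref{bound} therefore give
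\[|b(s)|\le C\delta+CL\,\min\{\delta,w\,r^{-2}\}.\]
We integrate this along a radial path from $y_p$ to $\Sigma_p$, and then within $\Sigma_p$. At $y_p$, the evolved frame differs by $O(Lw)$ from the normalized frame at time $s$. Hence the two frames differ on $\Sigma_p$ by at most $C\,(\delta+L\sqrt{w\delta})$. Consequently,
\begin{equation}\label{compare}
\Big|\int_{\Sigma_p}\omega_i(s)-\pi\,\langle z_p(s),e_i\rangle\Big|\le C\,(\delta+L\sqrt{w\delta})\,\varepsilon_p^2,
\end{equation}
where $C$ does not depend on $L$.

Let $R$ be the scalar curvature. The decomposition of the curvature operator gives $\Ric\cdot\,\omega_i=\frac R2\,\omega_i+2\,(\mathcal R(\omega_i)-A\,\omega_i)$. By \eqref{structure} and Stokes' theorem,
\begin{equation}\label{period}
\frac d{ds}\int_{\Sigma_p}\omega_i=\int_{\Sigma_p}\Big(2A-\frac R2\Big)\,\omega_i+O(L^2\delta^2\varepsilon_p^2).
\end{equation}
Together with \eqref{compare}, this proves the first assertion.

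Now fix $L$, and consider a sequence with $\eta\to0$ and $t\to\infty$. Then $w=o(\delta)$. By Proposition \ref{leading}(ii), we have $A=W_p(z(t))+o(\delta)$ and $R=4\operatorname{tr}A=o(\delta)$ on $\Sigma_p\times[t,t+L]$. Hence \eqref{compare} and \eqref{period} imply
\[|z_p(t+L)-z_p(t)-2L\,W_p(z(t))\,z_p(t)|\le(C+o(1))\,\delta\,\varepsilon_p^2.\]
Since $C$ does not depend on $L$, choosing $L$ large in terms of $\theta$ gives \eqref{step}.
\end{proof}

We next show that the charts do not deteriorate.

\begin{lemma}\label{improve}
Given $\eta>0$, there is a number $\tau>0$ with the following property. If a flow is $\eta_0$-admissible on $[0,t]$ and $\delta(0)+\delta(t)+\int_0^tw\le\tau$, then $g(t)$ has an $\eta$-chart.
\end{lemma}

\begin{proof}
Consider a sequence with $\tau\to0$. By Proposition \ref{decay}, $g(t)\to g_0$ smoothly on $\Omega$. Moreover, $N\to0$, and $r^2|\Rm|\le C\,(\varepsilon_p/r+\delta r)$ on $U_p$. We rescale by $r$ about any sequence of points. By Lemma \ref{basic}, there is a smooth limit. It is $(1+C\eta_0)$-bi-Lipschitz to the corresponding limit of the model metrics. There are three cases.

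\textit{Case 1:} Suppose that $r/\varepsilon_p$ stays bounded. The limit is simply connected and $\Lambda^{\sigma(p)}$ is flat, so the limit is hyperk\"ahler. It has Euclidean volume growth and square-integrable curvature, so it is ALE by \cite{BKN}. Its group at infinity is $\Z_2$. By Kronheimer's classification \cite{Kronheimer}, it is an Eguchi-Hanson manifold.

\textit{Case 2:} Suppose that $r/\varepsilon_p\to\infty$ and $r\to0$. The limit lifts to a flat metric on $\R^4\setminus\{0\}$. Its developing map is Lipschitz, so we may assume that it extends continuously and fixes the origin. A minimizing geodesic to the puncture develops to a segment. Hence the developing map preserves the distance to the puncture. It is thus a proper local isometry onto $\R^4\setminus\{0\}$, and therefore an isometry. The deck transformation is a free involution, so it becomes $x\mapsto-x$. The limit is the standard cone.

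\textit{Case 3:} Suppose that $r$ is bounded below. The limit is flat and equals $g_0$ on $\Omega$. By the argument of Case 2, it is isometric to $X\setminus S$ through a map which is the identity on $\Omega$.

We may therefore cover $M$ by an outer region, $16$ cores, and chains of dyadic annuli. Each piece is identified with its standard model up to an error which tends to $0$ uniformly in scale invariant $C^k$-norms. On an overlap, two identifications differ by a map which is close to an element of $O(4)$. We patch them as in the neck theorem of \cite{AC}. Working inward from $\Omega$, we compose each identification with this element of $O(4)$ and then interpolate by a cutoff function. Each point is affected by at most two interpolations, so the errors do not accumulate. The last rotation only changes the parameter of the core. This parameter lies in $E_{\sigma(p)}$, as the self-intersection of $\Sigma_p$ shows. We obtain $\eta$-charts with $\eta\to0$.
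\end{proof}

Let $\hat F(\zeta)=|\zeta|^{-4}F(\zeta)$. If $L|z|^2\le\theta\le1$, then \eqref{step} and Euler's identity give
\begin{equation}\label{recursion}
\begin{split}
\hat F(z(t+L))-\hat F(z(t))&=L\,|z|^2\,\big(|\nabla\hat F(z/|z|)|^2+O(\theta)\big),\\
|z(t+L)|^{-2}-|z(t)|^{-2}&=-L\,\big(8\,\hat F(z)+O(\theta)\big),
\end{split}
\end{equation}
where $z=z(t)$ on the right hand side.

\begin{proposition}\label{escape}
Given $c>0$, there are numbers $\delta_0,C>0$ with the following property. Let $\zeta^0$ be a configuration with non-zero entries such that $\hat F(\zeta^0)\ge c$ and $|\zeta^0|^2\le\delta_0$. Then the Ricci flow starting at $\bar g_{\zeta^0}$ exists and is $\eta_0$-admissible up to the time $T$ defined by $\int_0^T\delta^2=\delta_0$. For $t\in[0,T]$, we have
\[\hat F(z(t))\ge C^{-1},\qquad C^{-1}\le(1+T-t)\,\delta(t)\le C.\]
Moreover, for each $\eta>0$, the flow is $\eta$-admissible on $[0,t]$ whenever $\delta(t)$ is less than a positive constant which depends only on $\eta$, $c$, and $\Gamma$.
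\end{proposition}

\begin{proof}
By Sard's theorem, there is an interval $[c_1,c_2]\subset(0,c)$ of regular values of $\hat F$. We choose $\theta$ small compared to $c_1$, to $c_2-c_1$, and to the minimum of $|\nabla\hat F|^2$ over the unit vectors with $\hat F\in[c_1,c_2]$. Let $L,t_*,\eta$ be given by Proposition \ref{ode}. We decrease $\eta$ in terms of $L$, $t_*$, and $\theta$.

Let $[0,T')$ be the maximal interval on which the flow exists, is $\eta$-admissible, and satisfies $\int_0^t\delta^2<\delta_0$. Up to time $t_*$, the vector $z(t)$ stays relatively close to $\zeta^0$. After that, we apply \eqref{recursion} at the times $t_*+nL$. Each step changes $\hat F$ by less than $c_2-c_1$, and it increases $\hat F$ whenever $\hat F\in[c_1,c_2]$. Hence $\hat F\ge c_1$ at these times, and $|z|^{-2}$ decreases at a rate which is bounded above and below. Writing $\asymp$ for comparability with constants independent of $\delta_0$, we obtain
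\begin{equation}\label{rate}
\delta(s)^{-1}\asymp\delta(t)^{-1}+t-s\qquad\text{for }0\le s\le t<T'.
\end{equation}
It follows that $T'<\infty$ and that
\[\delta(t)\asymp\delta(0)+\int_0^t\delta^2\le2\delta_0,\qquad\int_0^tw\le C\,\delta(t)^{\frac14}.\]
If $\delta_0$ is small, Corollary \ref{bound} and Lemma \ref{improve} show that the flow is $\frac\eta2$-admissible on $[0,T')$. By Lemma \ref{basic}, the curvature stays bounded on this interval. Thus the flow extends past $T'$ and remains $\eta$-admissible for a short time. Therefore $T'=T$ and $\delta(T)\asymp\delta_0$. The remaining assertions follow from \eqref{rate}, Corollary \ref{bound}, and Lemma \ref{improve}.
\end{proof}

\section{Non-degeneracy of the lattice sums}\label{sums}

\begin{definition}\label{regular}
The lattice $\Gamma$ is \emph{regular} if the block matrix
\[(K_{p-q})_{p\in I,\,q\in J}:(S^2_0E_-)^J\to(S^2_0E_+)^I\]
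is invertible for all disjoint non-empty sets $I,J\subset S$ with $|I|=|J|$.
\end{definition}

On the unit sphere, the entries of $K(x)$ are multiples of the matrix coefficients of the five-dimensional irreducible representation of $S^3$. Hence the linear functionals on $\operatorname{Hom}(S^2_0E_-,S^2_0E_+)$ correspond bijectively to the harmonic quartic polynomials $H$. The functional $H$ takes the value
\[H(x)\,|x|^{-10}=\mathrm{const}\cdot H(\partial)\,|x|^{-2}\]
on $K(x)$.

\begin{proposition}\label{generic}
The lattices which are not regular form a proper real analytic subset of the space of lattices.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the product of the determinants in Definition \ref{regular}, viewed as a polynomial in the $15$ matrices $K_s$. Its value depends analytically on a basis of $\Gamma$, and the space of positively oriented bases is connected. It therefore suffices to find one regular lattice.

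\textit{Step 1:} Let $V\subset\operatorname{Hom}(S^2_0E_-,S^2_0E_+)$ be the annihilator of those $H$ which are odd in $x_4$. Its dual consists of those $H$ which are even in $x_4$. The space $V$ contains the invertible matrix $K(v)$, where $v=(0,0,0,1)$.

We claim that $\mathcal D$ does not vanish identically on $V^{15}$. Taking $K_s=\lambda_s\,K(v)$, we need to show that each determinant $\det(\lambda_{p-q})_{p\in I,\,q\in J}$ is a non-zero polynomial in the variables $\lambda_s$. Choose a variable which occurs. It occurs at most once in each row and in each column. The coefficient of its highest possible power is, up to sign, a smaller determinant of the same kind. The claim follows by induction.

\textit{Step 2:} We consider the lattices $\Gamma'\oplus\Z\ell v$, where $\Gamma'\subset\R^3$ and $\ell>0$. By symmetry, $\mathbf K(\ell)=(K_s)_{s\ne0}$ lies in $V^{15}$. We write $s=(s',\nu)$ with $s'\in\Gamma'/2\Gamma'$ and $\nu\in\Z/2\Z$. Let $\Xi$ be the set of primitive vectors, up to sign, in the lattice $\{\xi\in\R^3:\xi\cdot\Gamma'\subset\pi\Z\}$. Each $\xi\in\Xi$ defines a non-trivial character $\chi_\xi(s')=e^{i\xi\cdot s'}$.

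We choose $\Gamma'$ so that the numbers $|\xi|$, $\xi\in\Xi$, are linearly independent over $\Q$. This excludes only countably many proper analytic subsets of the space of inner products. Indeed, if the inner product degenerates along $\xi$ alone, then $|\xi|$ is the only one of these functions with a square root singularity.

For $H$ even in $x_4$, let $P_H(\xi)=H(i\xi,|\xi|)$. This is a real quartic polynomial on $\R^3$. If it vanishes, then $H$ is divisible by $|x|^2$, so $H=0$. The Fourier transform of $|x|^{-2}$ in the first three variables is $2\pi^2\,|\xi|^{-1}e^{-|\xi||x_4|}$. Applying Poisson summation in each layer $x_4=\pm n\ell$ with $n\ge1$ gives
\[\mathbf K(\ell)=\mathbf K^0+\sum_{\xi\in\Xi}\gamma_\xi(e^{-|\xi|\ell}).\]
Here $\mathbf K^0$ is the contribution of the layer $x_4=0$. Each $\gamma_\xi:(-1,1)\to V^{15}$ is an analytic curve, and the value of $H$ on the $(s',\nu)$-component of $\gamma_\xi(u)$ is
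\[\mathrm{const}\cdot\frac{P_H(\xi)}{|\xi|}\sum_{k,n\ge1,\ n\equiv\nu\ (2)}k^3\,\chi_\xi(s')^k\,u^{kn},\]
with a non-zero constant.

\textit{Step 3:} We claim that each non-zero linear functional $(H_s)_{s\ne0}$ on $V^{15}$ is non-zero on infinitely many of the curves $\gamma_\xi$. Suppose that it vanishes on all but finitely many. Put $H_0=0$ and $\hat P_\nu(\chi)=\sum_{s'}\chi(s')\,P_{H_{(s',\nu)}}$. Fix a non-trivial character $\chi$. The coefficients of $u$, $u^2$, and $u^4$ give
\[\hat P_1(\chi)=0,\qquad\hat P_0(\chi)+8\,\hat P_1(1)=0,\qquad\hat P_0(\chi)+8\,\hat P_0(1)+64\,\hat P_1(1)=0\]
at all but finitely many $\xi\in\Xi$ with $\chi_\xi=\chi$. By homogeneity, these equations hold on a coset of a lattice outside finitely many lines. Hence they hold identically.

Since $H_0=0$, the sum of $\hat P_0$ over all eight characters vanishes. The second equation therefore gives $\hat P_0(1)=56\,\hat P_1(1)$, and the third gives $504\,\hat P_1(1)=0$. Thus all $\hat P_\nu(\chi)$ vanish, and so do all $H_s$. This proves the claim.

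By the claim, we can inductively choose distinct $\xi_1,\dots,\xi_n$ and points $u_1,\dots,u_n$ such that the vectors $\gamma_{\xi_i}'(u_i)$ form a basis of $V^{15}$. The image of the map
\begin{equation}\label{sum}
(u_1,\dots,u_n)\mapsto\mathbf K^0+\sum_i\gamma_{\xi_i}(u_i)
\end{equation}
then has non-empty interior.

\textit{Step 4:} Suppose that $\mathcal D(\mathbf K(\ell))=0$ for all $\ell$. The left hand side is an absolutely convergent series of exponentials $e^{-\ell\sum n_\xi|\xi|}$. The exponents form a discrete set and determine the integers $n_\xi$. Hence every coefficient of the formal power series $\mathcal D(\mathbf K^0+\sum_\xi\gamma_\xi(u_\xi))$ vanishes. In particular, $\mathcal D$ vanishes on the image of \eqref{sum}. This contradicts Step 1.
\end{proof}

\begin{proposition}\label{short}
For every lattice $\Gamma$, there is a non-trivial homomorphism $\sigma:S\to\{\pm1\}$ such that $\sum_{s\in S_-}K_s\ne0$.
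\end{proposition}

\begin{proof}
Let $v$ be a shortest non-zero vector of $\Gamma$, and scale so that $|v|=1$. The polynomial $H(x)=16\langle x,v\rangle^4-12\langle x,v\rangle^2|x|^2+|x|^4$ is harmonic. It satisfies $H(\pm v)=5$ and $H(x)\ge-\frac54|x|^4$.

Let $a\in v+2\Gamma$ with $a\ne\pm v$. The vectors $\frac12(a\pm v)$ are non-zero elements of $\Gamma$, so the parallelogram law gives $|a|^2\ge3$. The open unit balls about these points $a$ are disjoint, and $|x|^{-6}$ is subharmonic. Therefore
\[\sum_{a\ne\pm v}|a|^{-6}\le\frac2{\pi^2}\int_{\{|x|\ge\sqrt3-1\}}|x|^{-6}=2+\sqrt3<4.\]
Hence $\sum_{a\in v+2\Gamma}H(a)\,|a|^{-10}>10-5$, so $K_s\ne0$ for the class $s$ of $v$.

Suppose that the sums in the statement vanish for all $\sigma$. Then the function $s\mapsto K_s$, extended by $0$ at $s=0$, has constant Fourier transform on $S$. It is thus supported at $0$, a contradiction.
\end{proof}

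\section{A cycle of configurations on which $F$ is positive}

In this section, $\Gamma$ is regular and $\sigma$ is not constant. For non-empty sets $I\subset S_+$ and $J\subset S_-$, let $\mathbb S_I\subset E_+^I$ and $\mathbb S_J\subset E_-^J$ be the unit spheres. We view $Y_{I,J}=\mathbb S_I\times\mathbb S_J$ as a set of configurations, and we put $P_{I,J}=Y_{I,J}\cap\{F>0\}$. The group $G=\{\pm1\}^S$ acts by changing the signs of the entries, and it preserves $F$. We use rational coefficients throughout.

\begin{lemma}\label{acyclic}
The set $P_{I,J}$ is non-empty, and $\tilde H_k(P_{I,J})^G=0$ for $k\le|I|+|J|-3$.
\end{lemma}

\begin{proof}
Let $i=|I|$ and $j=|J|$. The two orientations play symmetric roles, so we may assume that $i\ge j$. Changing the sign of one entry reverses the orientation of the corresponding sphere. Hence the $G$-invariant homology of $Y=Y_{I,J}$ is that of a point. It therefore suffices to show that $H_k(Y,P_{I,J})^G=0$ for $k\le i+j-2$.

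Let $Z=Y\cap\{F\le0\}$. We call a cohomology class \emph{odd} if it changes sign under $\zeta_p\mapsto-\zeta_p$ for each $p\in I$. By duality, $H_k(Y,P_{I,J})^G$ embeds in the odd part of $H^{3i+3j-2-k}(Z)$. Thus it suffices to show that $Z$ has no odd cohomology in degrees $\ge2i+2j$.

We consider the projection $f:Z\to\mathbb S_J$. For $p\in I$, the endomorphism $W_p$ depends only on $\zeta_-\in\mathbb S_J$. Let $N_p$ be the sum of its non-positive eigenspaces. Since $W_p$ is trace-free, $N_p\ne0$, and $\dim N_p=3$ if and only if $W_p=0$. The fiber of $f$ is the set where $\sum_p\langle W_p\zeta_p,\zeta_p\rangle\le0$. It deformation retracts equivariantly onto the unit sphere of $\bigoplus_pN_p$. This sphere has odd cohomology only if every $N_p$ has odd dimension. In that case, the odd cohomology lies in degree $i-1+2l$, where $l$ is the number of $p\in I$ with $W_p=0$.

Let $V_l\subset\mathbb S_J$ be the closed semialgebraic set on which at least $l$ of these $W_p$ vanish. We have shown that the odd part of the sheaf $R^nf_*\Q$ vanishes unless $n=i-1+2l$ for some $l\ge0$, and that it is then supported in $V_l$.

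Suppose that $l\le j$. By regularity, $l$ of the equations $W_p=0$ determine $l$ of the tensors $Q(\zeta_q)$ as linear functions of the others. Hence $V_l$ is empty for $l\ge j$, and $\dim V_l\le3(j-l)-1$ for $l<j$. By the Leray spectral sequence, $Z$ has no odd cohomology in degrees greater than
\[\max_{l\ge0}\,\big(i-1+2l+3(j-l)-1\big)=i+3j-2.\]
Since $i\ge j$, this number is less than $2i+2j$.
\end{proof}

Let $\Delta=\Delta_{S_+}\times\Delta_{S_-}$ be the product of the standard simplices with vertex sets $S_+$ and $S_-$. It has dimension $14$. We define $\mu:Y_{S_+,S_-}\to\Delta$ by $\mu(\zeta)=(|\zeta_p|^2)_{p\in S}$.

\begin{proposition}\label{cycle}
There is a compact set $\mathcal C\subset P_{S_+,S_-}$ such that the map
\[\mu_*:H_{14}(\mathcal C,\mathcal C\cap\mu^{-1}(\partial\Delta))\to H_{14}(\Delta,\partial\Delta)\]
is non-zero.
\end{proposition}

\begin{proof}
The faces of $\Delta$ are the products $\Delta_I\times\Delta_J$, which have dimension $|I|+|J|-2$. We construct an augmentation-preserving chain map $c$ on the cellular chain complex of $\Delta$. It will assign to $\Delta_I\times\Delta_J$ a $G$-invariant singular chain in $P_{I,J}$.

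For a vertex, we average a point of $P_{I,J}$ over $G$. Suppose that $c$ has been defined on the proper faces of $\Delta_I\times\Delta_J$. The image of the boundary is an invariant reduced cycle of degree $|I|+|J|-3$ in $P_{I,J}$. By Lemma \ref{acyclic} and averaging, it bounds an invariant chain in $P_{I,J}$. This defines $c$ on $\Delta_I\times\Delta_J$.

The chain map $\mu_\#\circ c$ sends each face to a chain in that face. By the acyclic carrier theorem, it sends the top cell to a representative of the fundamental class of $(\Delta,\partial\Delta)$. We take $\mathcal C$ to be the union of the supports of the chains constructed.
\end{proof}

\section{Existence of ancient solutions}\label{existence}

\begin{proposition}\label{limit}
Fix $c>0$, and consider a sequence of flows as in Proposition \ref{escape} with $\zeta^0\to0$. Suppose that $\min_p\varepsilon_p(T)$ is bounded away from $0$. After translating $T$ to $0$, a subsequence converges smoothly to an ancient solution which emerges from $(X,\sigma)$. The limit satisfies $\int_{-\infty}^0\delta^2=\delta_0$, as well as properties (ii) and (iii) in Theorem \ref{main}. If $\varepsilon_p(t)$ depends only on $\sigma(p)$ and $t$, then the limit has the asymptotics stated in Theorem \ref{every}.
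\end{proposition}

\begin{proof}
By Proposition \ref{escape}, $T\to\infty$. After the translation, $\delta(t)$ is comparable to $(1-t)^{-1}$. Corollary \ref{bound} gives $|\Ric|\le C(1-t)^{-1}$, and Lemma \ref{basic} gives $\varepsilon_p(t)\ge C^{-1}(1-t)^{-C}$. Hence the curvature is uniformly bounded on compact time intervals. At time $0$, the diameter is bounded above and the injectivity radius is bounded below. Hamilton's compactness theorem \cite{Hamilton2} gives a limit on $M_\sigma\times(-\infty,0]$. It emerges from $(X,\sigma)$ by the last assertion of Proposition \ref{escape}. The normalization passes to the limit by dominated convergence. It remains to prove the sharp asymptotics.

We may assume that $z(t)$ converges for each integer $t\le0$. For other $t$, we put $z(t)=z(\lfloor t\rfloor)$ in the limit; by Proposition \ref{ode}, this changes each $z_p$ by a relative error $O(\delta)$. For each $\theta>0$, there is an $L$ such that \eqref{step} and \eqref{recursion} hold for the limit at all sufficiently negative integer times.

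As in the proof of Proposition \ref{escape}, $\hat F(z(t))$ cannot cross a given interval of regular values downward once $-t$ is large. By Sard's theorem, $\hat F(z(t))$ therefore converges to a number $f>0$ as $t\to-\infty$. Moreover, $\nabla\hat F(z/|z|)\to0$. Otherwise, following \eqref{recursion} for a time equal to a small fixed multiple of $-t$ would increase $\hat F$ by a fixed amount, at arbitrarily negative times. Hence \eqref{recursion} gives
\begin{equation}\label{final}
|z|^2=\frac{1+o(1)}{8f\,(-t)},\qquad\nabla F(z)=4f\,|z|^2z+o(|z|^3)=\frac z{2\,(-t)}+o(|z|^3).
\end{equation}
This proves (ii). By Proposition \ref{leading}(iii), we have $\sup_{U_p}|\Ric|=(\frac12+o(1))\,(-t)^{-1}$ for each $p$ with $|z_p|\ge C^{-1}|z|$. This proves (iii).

Finally, $\langle\nabla F(z),z_+\rangle=\langle\nabla F(z),z_-\rangle=2F(z)$. Thus \eqref{final} implies $|z_\pm|^2=(\frac12+o(1))\,|z|^2$. If $\varepsilon_p$ depends only on $\sigma(p)$, then each $(-t)\,\varepsilon_p^4$ converges to a positive constant. Since $\sup_\Omega|\Ric|=O((-t)^{-\frac54})$ by Proposition \ref{decay}, the last assertion follows.
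\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\sigma$ is constant, so that $M_\sigma$ is a K3 surface. A compact ancient solution has non-negative scalar curvature. By the strong maximum principle, it is either static or has positive scalar curvature at some time. The second alternative is impossible on a spin manifold with non-zero $\hat A$-genus \cite{Lichnerowicz}. A static solution has bounded curvature, so it does not emerge from $(X,\sigma)$.

Now let $\sigma$ be non-constant. By Proposition \ref{generic}, we may assume that $\Gamma$ is regular. Let $\mathcal C$ be as in Proposition \ref{cycle}. Then $\hat F\ge c>0$ on $\mathcal C$. Let $\delta_0$ be given by Proposition \ref{escape}, and fix a small number $\lambda>0$. For $\zeta\in\mathcal C$ with non-zero entries, we consider the flow starting at $\bar g_{\lambda\zeta}$, and we define
\[\Psi(\zeta)=\bigg(\frac{\varepsilon_p(T)^4}{\sum_{\sigma(q)=\sigma(p)}\varepsilon_q(T)^4}\bigg)_{p\in S}\in\Delta.\]
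The manifolds $M_{\lambda\zeta}$ form a locally trivial family, and the initial metrics depend smoothly on $\zeta$. Hence $T$ and $\Psi$ are continuous in $\zeta$.

We have $T\le C\lambda^{-2}$. By Lemma \ref{basic}, it follows that $\Psi_p(\zeta)\le C_\lambda\,|\zeta_p|^2$, where $C_\lambda$ does not depend on $\zeta$. We now collapse $\partial\Delta$ to a point. The maps $(1-s)\,\mu+s\,\Psi$, $s\in[0,1]$, then extend to a continuous homotopy of maps $\mathcal C\to\Delta/\partial\Delta$, each of which sends $\mathcal C\cap\mu^{-1}(\partial\Delta)$ to the base point. By Proposition \ref{cycle}, $\Psi$ induces a non-zero map on $H_{14}$. Since $\Delta/\partial\Delta$ is a $14$-sphere, $\Psi$ is onto. Hence there is a configuration $\zeta\in\mathcal C$ with non-zero entries such that $\Psi(\zeta)=m$.

For this flow, $\delta(T)$ and $\hat F(z(T))$ are bounded below independently of $\lambda$. Since $F(z)\le C\,|z_+|^2\,|z_-|^2$, both $|z_+(T)|$ and $|z_-(T)|$ are bounded below. Therefore $\varepsilon_p(T)^4\ge C^{-1}m_p$. We let $\lambda\to0$ and apply Proposition \ref{limit}. This gives an ancient solution which satisfies (ii), (iii), and the identity in (i).

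Finally, if $\delta_0$ is small, Lemma \ref{neck} shows that the set $\{|\Rm|>1\}$ consists of $16$ clusters of small diameter which are far apart. The unordered list of the numbers $\varepsilon_p(t)$ is thus an isometry invariant. Since $\int_{-\infty}^0\delta^2=\delta_0$, two of our solutions can be isometric only with the same origin of time. The list at time $0$ determines $m$ up to finitely many possibilities. This completes the proof of (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
Let $\sigma$ be a non-trivial homomorphism for which $K_\sigma=\sum_{s\in S_-}K_s$ is non-zero. Such a homomorphism exists by Proposition \ref{short}. For $\Gamma=\Z^4$, the pattern of \cite{BK} has this property because $\omega\ne0$. Choose $v\in E_-$ with $K_\sigma Q(v)\ne0$. This endomorphism is trace-free, so it has an eigenvector $u\in E_+$ with positive eigenvalue. Put $\zeta_p=u$ for $p\in S_+$ and $\zeta_q=v$ for $q\in S_-$. Then
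\[F(\zeta)=8\,\big\langle(K_\sigma Q(v))\,u,u\big\rangle>0.\]
The flow starting at $\bar g_{\lambda\zeta}$ is invariant under translation by the subgroup $S_+$, which acts transitively on $S_+$ and on $S_-$. Hence $\varepsilon_p(t)$ depends only on $\sigma(p)$ and $t$. As in the previous proof, $|z_+(T)|$ and $|z_-(T)|$ are bounded below independently of $\lambda$, and therefore so are all $\varepsilon_p(T)$. We let $\lambda\to0$ and apply Proposition \ref{limit}.
\end{proof}

\end{document}
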